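\documentclass[a4paper,reqno]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\iu}{\mathrm i}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cR}{\mathcal R}
\newcommand{\cO}{\mathcal O}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}

\title[Optimal flux for the doped triangular Hubbard model]{One flux quantum per particle:\\ Optimal flux for the doped triangular Hubbard model}
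\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The flux phase conjecture predicts that lattice fermions of density $\nu$ per spin have their lowest energy in a uniform magnetic field of flux $2\pi\nu$ per unit cell. It is known on the square lattice at half filling by a theorem of Lieb, and for free fermions at quarter filling by a very recent result.

We prove the conjecture for the weakly interacting Hubbard model on the triangular lattice, for \emph{all densities in an interval} around $\nu=1/2$ and for either sign of the interaction. The competing magnetic fields are arbitrary. On an $L\times L$ torus, every minimizing field has flux $\pi\nu$ through all triangles, or $-\pi\nu$ through all triangles, up to an error smaller than any power of $1/L$. In the thermodynamic limit the optimal flux therefore varies continuously with the density, through rational and irrational multiples of $\pi$ alike.

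The proof compares the model with a doubled system which is gapped in every magnetic field. The energy of that system is a smooth, almost local function of the fluxes. Its first variation is cancelled by a suitable chemical potential, which exists because the relevant gap has a non-zero label.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

A magnetic field cannot lower the ground state energy of one spinless particle. For many fermions on a lattice it can, as was noticed in the study of the Hubbard and Heisenberg models \cite{AM}. The flux phase problem asks which field lowers the energy most.

In 1989, Hasegawa, Lederer, Rice and Wiegmann \cite{HLRW} proposed an answer on numerical grounds: at density $\nu$ per spin, the best flux per unit cell of the square lattice is $2\pi\nu$. The same rule was put forward for the triangular and honeycomb lattices in \cite{HHKM}, and Rammal and Bellissard \cite{RB} supported it by a semiclassical analysis. These works compare uniform fields only. Lieb and Loss \cite{LL} posed the problem for fields which may vary arbitrarily from face to face, and this is the form that we consider. At half filling the rule gives their canonical flux, namely $\pi/2$ per triangle; see also Rokhsar \cite{Rokhsar}.

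In 1994, Lieb \cite{Lieb} solved the half-filled problem for the Hubbard model on the square and honeycomb lattices. His proof was simplified and extended by Macris and Nachtergaele \cite{MN}, and the stability of the $\pi$-flux phase for a $\Z_2$ gauge field was proved by Goller and Porta \cite{GP}. The method is reflection positivity, which relies on a particle-hole transformation and is tied to half filling. On the triangular lattice, optimal fluxes were found for the Falicov--Kimball model at strong coupling \cite{GMMU}. Very recently, Lieb's question about the quarter-filled square lattice was answered in \cite{Quarter}: for free fermions, the two uniform fields of flux $\pm\pi/2$ are the only periodic minimizers of the energy density.

These theorems concern isolated commensurate densities. The conjecture says more, namely that the optimal field follows the density when the system is doped.

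\subsection{Goals and structure}
We prove this on the triangular lattice, for an interval of densities and with a weak Hubbard interaction. There are three obstacles. A small change of the flux is not a small perturbation of the Hamiltonian. Competing fields can close the spectral gap, so that the interaction cannot be treated perturbatively. Finally, there are two optimal fields, exchanged by time reversal, and mixtures of them have to be excluded.

The main result, Theorem \ref{thm:main}, is stated below and proved in Section \ref{sec:proof}. Appendix \ref{app:resolvent} contains a resolvent estimate, and Appendix \ref{app:local} contains the locality estimates. We use two external results, both stated where they are needed: the stability of free fermion gaps under weak interactions \cite{Hastings,DRS}, and the quasi-local response formula for gapped ground states \cite{BMNS,NSY}.

\subsection{The setting}
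Let $a_1,a_2,a_3\in\R^2$ be unit vectors with $a_1+a_2+a_3=0$. They generate the triangular lattice $\Lambda$. For even $L$, the torus $\Lambda_L=\Lambda/L\Lambda$ has $L^2$ sites and $2L^2$ elementary triangles. We write $p\sim q$ if the triangles $p$ and $q$ share an edge.

A \emph{gauge field} $A$ assigns a phase $A_{xy}=-A_{yx}\in\T=\R/2\pi\Z$ to each oriented edge. Its flux $\theta_p\in\T$ is the sum of the phases counterclockwise around $p$. A flux configuration on the torus comes from a gauge field if and only if $\sum_p\theta_p=0$ in $\T$. The hopping matrix $T$ has entries $T(x,y)=e^{\iu A_{xy}}$ for nearest neighbours and zero otherwise. The Hubbard Hamiltonian is
\[
H(A)=-\sum_{x,y\in\Lambda_L}\sum_{\sigma=\uparrow,\downarrow}T(x,y)\,c^*_{x\sigma}c_{y\sigma}+U\sum_{x\in\Lambda_L}n_{x\uparrow}n_{x\downarrow}.
\]
Let $E_N(A)$ be its lowest eigenvalue in the sector with $N$ particles of each spin, and put $\nu=N/L^2$.

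Since $2L^2\cdot\pi\nu=2\pi N$, there are gauge fields with constant flux $\pi\nu$ or $-\pi\nu$ per triangle. Let $A_\nu$ be any one of them. We measure the distance from these two flux configurations by
\begin{equation}\label{eq:D}
D_\nu(\theta):=\sum_p(\cos\theta_p-\cos\pi\nu)^2+\sum_{p\sim q}\bigl|e^{\iu\theta_p}-e^{\iu\theta_q}\bigr|^2 .
\end{equation}

\begin{theorem}\label{thm:main}
There are positive constants $\nu_0,U_0,L_0,c$, and a constant $C_k$ for each $k\geq1$, with the following properties. Let $L\geq L_0$ be even, $|U|\leq U_0$ and $|\nu-\frac12|\leq\nu_0$. Then:
\begin{enumerate}[leftmargin=*,label=(\roman*)]
\item every gauge field $A$, with flux configuration $\theta$, satisfies
\begin{equation}\label{eq:main}
E_N(A)\geq E_N(A_\nu)+c\,D_\nu(\theta)-C_kL^{-k};
\end{equation}
\item in the same sector, $H(A_\nu)$ has a unique ground state and a spectral gap of at least $c$.
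\end{enumerate}
\end{theorem}

We write $\cO(L^{-\infty})$ for a quantity which is $\cO(L^{-k})$ for every $k$.

\begin{corollary}\label{cor:main}
Under the same assumptions, let $A$ minimize $E_N$. Then, for one choice of the sign,
\[
\max_p\dist(\theta_p,\pm\pi\nu)=\cO(L^{-\infty}).
\]
In particular, if $N/L^2\to\nu_\infty\in(\frac12-\nu_0,\frac12+\nu_0)$, the optimal flux per unit cell converges uniformly to $2\pi\nu_\infty$, up to a global sign. This holds whether or not $\nu_\infty$ is rational.
\end{corollary}

\begin{remark}
The case $U=0$ is the flux phase conjecture for free fermions on this interval of densities. The last term in \eqref{eq:main} accounts for paths that wind around the torus. For instance, $E_N(A_\nu)$ depends on the two holonomies of $A_\nu$, which we have not fixed. On certain square tori, a modulated field beats all uniform ones by an exponentially small amount \cite{Quarter}.

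We do not compute $\nu_0$ and $U_0$, and we make no claim about densities outside this interval or about strong interactions.
\end{remark}

\section{Proof of Theorem \ref{thm:main} and Corollary \ref{cor:main}}\label{sec:proof}

Throughout, $L$ is even and large, and all constants are independent of $L$, $N$, $U$, the gauge field and the chemical potential. We abbreviate $D=D_{1/2}$ and $z_p=e^{\iu\theta_p}$.

We also use $L$-periodic flux configurations on the whole lattice $\Lambda$. These obey no constraint on the total flux, and they include the lifts of all configurations on the torus. For them, the sums in \eqref{eq:D} run over one period cell, and $\tr X=\sum_xX(x,x)$ denotes the trace per period cell. It is a trace on the algebra generated by the magnetic shifts and the periodic functions. The ordinary trace on the torus is denoted by $\Tr$.

The proof has five steps.
\begin{enumerate}[leftmargin=*,label={\it Step \arabic*.}]
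\item We prove a stability estimate for free fermions at half filling.
\item We bound the energy from below with the help of a Hamiltonian that is gapped for all fields.
\item We show that this lower bound is a local functional of the flux.
\item We count the particles below the gap in a uniform field.
\item We choose the chemical potential and absorb all corrections into the estimate of Step 1.
\end{enumerate}

\subsection{Step 1: a stability estimate}
Let $W_j$ be the unitary shift by $a_j$ carrying the phases of $A$, so that $T=\sum_j(W_j+W_j^*)$. Then
\begin{equation}\label{eq:square}
T^2=6+Z+Y,\qquad Z:=\sum_j\bigl(W_j^2+W_j^{-2}\bigr),\qquad Y:=\sum_{i<j}\{W_i+W_i^*,W_j+W_j^*\}.
\end{equation}
The operator $Z$ preserves the four cosets of $2\Lambda$, and on each of them it is the hopping matrix of a triangular lattice. Each triangle $P$ of these coarse lattices consists of a central elementary triangle $p$ and its three neighbours. Every $p$ is the centre of exactly one $P$, and the flux $\Phi_P$ is given by
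\[
e^{\iu\Phi_P}=z_p\prod_{q\sim p}z_q .
\]
The operator $Y$ is a sum of twelve weighted shifts by the distinct vectors $\pm a_i\pm a_j$, none of which lies in $2\Lambda$. Each weight comes from two paths that enclose a rhombus $p\sim q$, so it has modulus $|1+z_pz_q|$. Hence
\begin{equation}\label{eq:Ynorm}
\tr Y^2=4\sum_{p\sim q}|1+z_pz_q|^2 .
\end{equation}
For $\theta\equiv\pi/2$ we have $Y=0$ and $\Phi\equiv0$.

\begin{proposition}\label{prop:half}
There is $c_0>0$ such that every $L$-periodic flux configuration $\theta$ satisfies
\[
\tr|T_\theta|\leq\tr|T_{\pi/2}|-c_0D(\theta).
\]
\end{proposition}

\begin{proof}
Let $t>0$ and $G=(t+6+Z)^{-1}$. The resolvent identity gives
\[
(t+T^2)^{-1}=G-GYG+GY(t+T^2)^{-1}YG .
\]
The second term has zero diagonal, because $Y$ changes the coset and $G$ does not. Since $T^2\leq36$ and $Z\leq6$, the trace of the third term is at least $(t+36)^{-3}\tr Y^2$. Applying Lemma \ref{lem:resolvent} to the first term, we find
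\[
\tr(t+T_\theta^2)^{-1}-\tr(t+T_{\pi/2}^2)^{-1}\geq\kappa(t+6)\sum_P|1-e^{\iu\Phi_P}|^2+\frac{\tr Y^2}{(t+36)^3},
\]
where $\kappa$ is a positive continuous function. We insert this in
\[
|T|=\frac1\pi\int_0^\infty\Bigl(\frac1t-\frac1{t+T^2}\Bigr)\sqrt t\,dt .
\]
By \eqref{eq:Ynorm}, it remains to bound $D$ by a multiple of $\sum_P|1-e^{\iu\Phi_P}|^2+\sum_{p\sim q}|1+z_pz_q|^2$. Replacing $z_q$ by $-\overline{z_p}$ costs $|1+z_pz_q|$. Therefore, if $p$ is the centre of $P$,
\[
2|\cos\theta_p|=|1+\overline{z_p}^{\,2}|\leq|1-e^{\iu\Phi_P}|+\sum_{q\sim p}|1+z_pz_q|,
\qquad |z_p-z_q|\leq2|\cos\theta_p|+|1+z_pz_q| .
\]
This gives the required bound.
\end{proof}

\subsection{Step 2: a comparison Hamiltonian which is always gapped}
Let $D_x(\theta)$ be the sum of those terms of $D(\theta)$ that involve only triangles in the hexagon of radius $2$ around $x$. On the torus as well as on the plane we have the operator inequalities
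\begin{equation}\label{eq:localgap}
Z\geq-3-C\sqrt{D_\cdot},\qquad Y\geq-C\sqrt{D_\cdot},
\end{equation}
where $\sqrt{D_\cdot}$ is multiplication by $\sqrt{D_x}$.

Indeed, $Z$ is the sum of the $3\times3$ hopping matrices of the upward pointing coarse triangles, and each site belongs to three of these. The matrix of $P$ is bounded below by $-1-\frac23|\Phi_P|$, where $\Phi_P\in[-\pi,\pi]$. Moreover $|1-e^{\iu\Phi_P}|\leq4|\cos\theta_p|+\sum_{q\sim p}|z_p-z_q|$. This proves the first inequality. The second follows from $|\langle\psi,Y\psi\rangle|\leq\sum_{x,y}|Y(x,y)||\psi(x)|^2$ and $|1+z_pz_q|\leq2|\cos\theta_p|+|z_p-z_q|$.

Choose a small $\delta>0$ and a smooth function $\chi:\R\to[0,1]$ which vanishes below $\delta$ and equals $1$ above $2\delta$. Put $m_x(\theta)=\chi(D_x(\theta))$. By \eqref{eq:square} and \eqref{eq:localgap} we can fix $\delta$ so that
\begin{equation}\label{eq:Tm}
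T^2+Cm\geq2 .
\end{equation}
There is a constant $C'$ such that at most $C'D(\theta)$ sites have $D_x(\theta)>\delta/2$. We fix $\epsilon=\min\{1/2,\,c_0/(4C')\}$, so that
\begin{equation}\label{eq:eps}
\epsilon\,\#\{x:D_x(\theta)>\delta/2\}\leq\tfrac14c_0D(\theta).
\end{equation}

We now add a second copy of the lattice with the opposite hopping. Such a doubling is used by Hastings \cite{Hastings}. Here we couple the two copies only where the flux is far from $\pm\pi/2$ or changes sign:
\[
h:=\begin{pmatrix}-T&\epsilon m\\ \epsilon m&T\end{pmatrix}.
\]

\begin{lemma}\label{lem:gap}
There is $g>0$ such that $g\leq|h|\leq7$ for every gauge field, on the torus or on the plane.
\end{lemma}

\begin{proof}
After a constant change of basis in $\mathbb C^2$, the operator $h$ is off-diagonal with entries $T\pm\iu\epsilon m$. Let $\|\psi\|=1$ and $\lambda=\|(T\pm\iu\epsilon m)\psi\|$. Taking the imaginary part of the expectation gives $\epsilon\langle\psi,m\psi\rangle\leq\lambda$. Also $\|T\psi\|\leq\lambda+\epsilon$. So \eqref{eq:Tm} yields $2\leq(\lambda+\epsilon)^2+C\lambda/\epsilon$, and hence $\lambda\geq\min\{1/2,\epsilon/C\}$. The upper bound is clear.
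\end{proof}

The triangle inequality for the trace norm gives
\begin{equation}\label{eq:tracenorm}
\bigl|\tfrac12\Tr|h|-\Tr|T|\bigr|\leq\epsilon\sum_xm_x ,
\end{equation}
and the same holds with $\tr$ in place of $\Tr$. Define $\cF(\theta):=-\frac12\tr|h|$ for $L$-periodic $\theta$. Since $m=0$ for $\theta\equiv\pi/2$, Proposition \ref{prop:half} and \eqref{eq:eps} imply
\begin{equation}\label{eq:Fcoercive}
\cF(\theta)\geq\cF(\pi/2)+\tfrac34c_0D(\theta).
\end{equation}

On the torus, let both copies carry spin, and consider
\[
\widetilde H(A;\mu,U):=d\Gamma(h\otimes 1_{\rm spin})-\mu\sum_{x,\sigma}n_{x\sigma}+U\sum_xn_{x\uparrow}n_{x\downarrow}.
\]
The last two terms act on the first copy only. Let $\widetilde E(A;\mu,U)$ be the ground state energy on the whole Fock space. We use the following known result.

\begin{theorem}[Hastings \cite{Hastings}; De Roeck and Salmhofer \cite{DRS}]\label{thm:stability}
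Consider fermions on a finite torus with a fixed number of orbitals per site. Let $h$ be a self-adjoint one-particle operator of bounded range and bounded norm, with no spectrum in $(-g,g)$. There are $J,g'>0$, depending only on these data and not on the size of the torus, with the following property. If the $V_x$ are even self-adjoint on-site operators with $\|V_x\|\leq J$, then $d\Gamma(h)+\sum_xV_x$ has a unique ground state and a gap of at least $g'$.
\end{theorem}

By Lemma \ref{lem:gap}, there is $J_0>0$ such that $\widetilde H(A;\mu,U)$ has a unique ground state and a gap of at least $g'$ for \emph{every} $A$, provided $|\mu|,|U|\leq J_0$.

As a trial state for $\widetilde H$, take the product of a state realizing $E_N(A)$ in the first copy and a free ground state of the second copy. The coupling term has zero expectation in it. Since $\Tr T=0$, we obtain
\[
\widetilde E(A;\mu,U)\leq E_N(A)-2\mu N-\Tr|T| .
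\]
We also have $\widetilde E(A;0,0)=-\Tr|h|$. Together with \eqref{eq:tracenorm}, this gives
\begin{equation}\label{eq:comparison}
E_N(A)-2\mu N\geq-\tfrac12\Tr|h|+\bigl[\widetilde E(A;\mu,U)-\widetilde E(A;0,0)\bigr]-\epsilon\sum_xm_x(\theta).
\end{equation}

\subsection{Step 3: local functionals}
We call a function $\cG$ of $L$-periodic flux configurations \emph{local of order $j$ and size $\lambda$} if
\[
\cG(\theta)=\sum_{x\in\Lambda_L}\sum_{r\geq1}v_r(\theta_{x+\cdot}),
\]
where the functions $v_r$ have the following properties:
\begin{itemize}[leftmargin=2em]
\item $v_r$ is a function of the fluxes in the hexagon of radius $r$ around the origin;
\item it is invariant under $\theta\mapsto-\theta$ and under the rotation of the lattice by $\pi$;
\item its partial derivatives of orders $0,\dots,j$ are bounded by $\lambda\,\cO(r^{-\infty})$.
\end{itemize}
We write $\overline\cG(t):=L^{-2}\cG(\theta\equiv t)$ for the value per site at constant flux. The derivatives of $\overline\cG$ up to order $j$ are $\cO(\lambda)$.

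The next lemma is proved in Appendix \ref{app:local}.

\begin{lemma}\label{lem:local}
Let $A$ be a gauge field on the torus with flux configuration $\theta$.
\begin{enumerate}[leftmargin=*,label=(\roman*)]
\item $\cF$ is local of order $3$ and size $1$, and $-\frac12\Tr|h|=\cF(\theta)+\cO(L^{-\infty})$.
\item For $|\mu|,|U|\leq J_0$ there are local functionals $\cN_{\mu,U}$ and $\cV_{\mu,U}$ of order $2$ and size $1$, whose terms depend smoothly on $\mu$ and $U$, such that in the ground state of $\widetilde H(A;\mu,U)$
\[
\sum_{x,\sigma}\langle n_{x\sigma}\rangle=\cN_{\mu,U}(\theta)+\cO(L^{-\infty}),\qquad
\sum_x\langle n_{x\uparrow}n_{x\downarrow}\rangle=\cV_{\mu,U}(\theta)+\cO(L^{-\infty}).
\]
\end{enumerate}
\end{lemma}

By the Feynman--Hellmann formula, the square bracket in \eqref{eq:comparison} equals $\cW(\theta)+\cO(L^{-\infty})$, where
\begin{equation}\label{eq:W}
\cW:=\int_0^U\cV_{0,u}\,du-\int_0^\mu\cN_{\mu',U}\,d\mu'
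\end{equation}
is local of order $2$ and size $|\mu|+|U|$.

A local functional which is stationary at $\pi/2$ is controlled by $D$. This remains true for configurations in which both signs of the flux occur.

\begin{lemma}\label{lem:taylor}
If $\cG$ is local of order $2$ and size $\lambda$, and $\overline\cG{}'(\pi/2)=0$, then
\[
|\cG(\theta)-\cG(\pi/2)|\leq C\lambda D(\theta)\qquad\text{for all }\theta .
\]
\end{lemma}

\begin{proof}
Let $b_{r,p}$ be the value of $\partial v_r/\partial\theta_p$ at $\theta\equiv\pi/2$, and put
\[
\widetilde v_r(\theta):=v_r(\theta)-v_r(\pi/2)+\sum_pb_{r,p}\cos\theta_p .
\]
This function and its gradient vanish at $\theta\equiv\pi/2$. Since it is even, the same is true at $\theta\equiv-\pi/2$.

Let $D^{(r)}$ be the part of $D$ that belongs to the hexagon of radius $r$. The $6r^2$ triangles of this hexagon are connected through their edges, so
\[
\min_\pm\max_p\dist(\theta_p,\pm\pi/2)^2\leq Cr^2D^{(r)}(\theta),
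\]
where $p$ runs over the hexagon. Taylor's formula at the nearer of the two constant configurations gives $|\widetilde v_r|\leq\lambda\,\cO(r^{-\infty})D^{(r)}$. Summing over all translates and over $r$ yields at most $C\lambda D(\theta)$.

It remains to sum the terms $b_{r,p}\cos\theta_{x+p}$. In this sum, the coefficient of a given $\cos\theta_q$ is $\sum_r\sum_pb_{r,p}$, where $p$ runs over the triangles that point in the same direction as $q$. The rotation by $\pi$ exchanges the two directions. Hence this coefficient equals $\frac12\overline\cG{}'(\pi/2)=0$.
\end{proof}

\subsection{Step 4: the gap label}
Fix $\nu_1>0$ such that $m=0$ for the constant fluxes $\pm\pi\nu$ with $|\nu-\frac12|\leq\nu_1$. For these fields $T$ is invertible by \eqref{eq:Tm}. The following lemma is a finite volume form of the linear relation between density and flux of Wannier and St\v reda \cite{Wannier,Streda}. As in \cite{CMM}, the slope is constant because it is an integer that varies continuously with the field.

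\begin{lemma}\label{lem:label}
If $\nu=N/L^2$ and $|\nu-\frac12|\leq\nu_1$, the hopping matrix of $A_\nu$ has exactly $N$ positive eigenvalues.
\end{lemma}

\begin{proof}
Let $n(N)$ be the number of positive eigenvalues. By Lemma \ref{lem:local}(ii),
\[
2n(N)=L^2\,\overline\cN_{0,0}(\pi N/L^2)+\cO(L^{-\infty}).
\]
Thus $n(N)$ does not depend on the choice of $A_\nu$, and its second differences are $\cO(L^{-2})$. Being integers, they vanish, so $n$ is affine. It is enough to check the claim for $N=L^2/2$ and $N=L^2/2+1$.

For these two values, $\xi:=\cos\pi\nu$ equals $0$ and $-\sin(\pi/L^2)$ respectively. By \eqref{eq:localgap}, the spectrum of $Z$ lies in $[-3-\cO(L^{-2}),6]$, so $S:=(6+Z)^{1/2}\geq1$. For real $y$ we have
\[
\bigl|\sgn y-\tfrac32y+\tfrac12y^3\bigr|\leq(y^2-1)^2 .
\]
Apply this to the quotient of an eigenvalue of $T$ and an eigenvalue of $S$. Multiply by the squared modulus of the overlap of the two eigenvectors, and sum over all pairs. The result is
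\[
\bigl|\Tr\sgn T-\tfrac32\Tr TS^{-1}+\tfrac12\Tr T^3S^{-3}\bigr|\leq\Tr(T^2-S^2)^2=\Tr Y^2=48L^2\xi^2 .
\]
Only the parts of $T$ and $T^3$ that preserve the cosets of $2\Lambda$ contribute to these traces. For $T$ this part is zero. For $T^3$ it comes from the twelve closed three-step walks, and from the six three-step walks to each point $\pm2a_j$. When closed by the straight path, four of the latter enclose one triangle and two enclose three triangles, with both orientations equally often. So this part of $T^3$ is
\[
12\xi+(4\cos\pi\nu+2\cos3\pi\nu)Z=12\xi-(2\xi-8\xi^3)Z .
\]
Consequently
\[
2n(N)-L^2=\Tr\sgn T=-\xi\Tr\varphi(Z)+\cO(L^2\xi^2),\qquad\varphi(z):=\frac{6-z}{(6+z)^{3/2}} .
\]
For $\xi=0$ this gives $n=L^2/2$. The function $\varphi$ is convex on $(-6,6]$ and $\Tr Z=0$. Hence $L^{-2}\Tr\varphi(Z)$ lies between $\varphi(0)=1/\sqrt6$ and $\frac23\varphi(-3)+\frac13\varphi(6)+o(1)=2/\sqrt3+o(1)$. For $N=L^2/2+1$, the even integer $2n(N)-L^2$ therefore lies in $(1,4)$ and equals $2$.
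\end{proof}

For $A=A_\nu$ the two copies decouple, and $\widetilde H$ conserves the number of particles of each spin in the first copy. The ground state is unique and continuous in $(\mu,U)$, so these numbers keep the values that they have at $\mu=U=0$. By Lemma \ref{lem:label}, both are equal to $N$. This has three consequences for $|\mu|,|U|\leq J_0$.

First, Theorem \ref{thm:main}(ii) holds. Second, \eqref{eq:comparison} is an equality for $A=A_\nu$, so that
\begin{equation}\label{eq:equality}
E_N(A_\nu)-2\mu N=\cF(\pi\nu)+\cW(\pi\nu)+\cO(L^{-\infty}).
\end{equation}
Third, $\overline\cN_{\mu,U}(\pi N/L^2)=2N/L^2+\cO(L^{-\infty})$. Comparing two consecutive values of $N$ and using the bound on the second derivative, we get the St\v reda formula
\begin{equation}\label{eq:streda}
\overline\cN_{\mu,U}{}'(\pi\nu)=\frac2\pi+\cO(L^{-2}).
\end{equation}

\subsection{Step 5: proof of Theorem \ref{thm:main}(i)}
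Put $\eta=\pi\nu-\pi/2$ and $\Psi(t)=t+\eta\sin t$. For small $\eta$ this is an odd diffeomorphism of $\T$ which maps $\pm\pi/2$ to $\pm\pi\nu$. Given the flux configuration $\theta$ of $A$, define $\vartheta$ by $\theta_p=\Psi(\vartheta_p)$. The configuration $\vartheta$ need not come from a gauge field on the torus, but it is $L$-periodic, so \eqref{eq:Fcoercive} applies to it. We write
\[
\cF(\theta)+\cW(\theta)=\cF(\vartheta)+\cR(\vartheta),\qquad\cR:=\cF\circ\Psi-\cF+\cW\circ\Psi .
\]
Since $\cF$ is local of order $3$, the functional $\cR$ is local of order $2$ and size $|\eta|+|\mu|+|U|$.

We now choose $\mu$. Since $\Psi'(\pi/2)=1$, formula \eqref{eq:W} gives
\[
\overline\cR{}'(\pi/2)=\cO(|\eta|+|U|)-\int_0^\mu\overline\cN_{\mu',U}{}'(\pi\nu)\,d\mu' ,
\]
where the first term does not depend on $\mu$. By \eqref{eq:streda} and the intermediate value theorem, if $\nu_0$ and $U_0$ are small there is a $\mu=\cO(|\eta|+|U|)$, independent of $A$, for which $\overline\cR{}'(\pi/2)=0$. After decreasing $\nu_0$ and $U_0$, Lemma \ref{lem:taylor} gives
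\begin{equation}\label{eq:R}
\cR(\vartheta)\geq\cR(\pi/2)-\tfrac14c_0D(\vartheta).
\end{equation}

We may also assume that $|D_x(\theta)-D_x(\vartheta)|\leq C|\eta|\leq\delta/2$. Then $m_x(\theta)\neq0$ implies $D_x(\vartheta)>\delta/2$, and \eqref{eq:eps} yields $\epsilon\sum_xm_x(\theta)\leq\frac14c_0D(\vartheta)$. We insert this bound, \eqref{eq:Fcoercive} and \eqref{eq:R} in \eqref{eq:comparison}:
\[
E_N(A)-2\mu N\geq\cF(\pi/2)+\cR(\pi/2)+\tfrac14c_0D(\vartheta)-\cO(L^{-\infty}).
\]
The first two terms on the right add up to $\cF(\pi\nu)+\cW(\pi\nu)$. By \eqref{eq:equality},
\[
E_N(A)\geq E_N(A_\nu)+\tfrac14c_0D(\vartheta)-\cO(L^{-\infty}).
\]
Finally, $\Psi$ is uniformly Lipschitz and $\cos\Psi(t)-\cos\pi\nu$ vanishes at $t=\pm\pi/2$. Hence $D_\nu(\theta)\leq CD(\vartheta)$, which proves \eqref{eq:main}. \qed

\subsection{Proof of Corollary \ref{cor:main}}
A minimizer has $E_N(A)\leq E_N(A_\nu)$, so $D_\nu(\theta)=\cO(L^{-\infty})$. Any two triangles are joined by a chain of $\cO(L)$ adjacent ones. Hence the second sum in \eqref{eq:D} shows that all fluxes agree up to $\cO(L^{-\infty})$. The first sum identifies their common value as $\pi\nu$ or $-\pi\nu$. \qed

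\appendix

\section{A resolvent estimate on the triangular lattice}\label{app:resolvent}

Here we prove the estimate on $Z$ that was used in Step 1. We insert the zero field Green function, multiplied by suitable phases, into a variational principle. Dressing a kernel in this way is the basic device of the gauge covariant perturbation theory of Cornean and Nenciu \cite{CN,Nenciu}. We build the phases by attaching a string to each face, as in \cite[Section II]{LL}.

\begin{lemma}\label{lem:resolvent}
There is a positive continuous function $\kappa$ on $(6,\infty)$ such that, for every $L$-periodic flux configuration and every $s>6$,
\[
\tr(s+Z)^{-1}\geq\tr(s+Z_0)^{-1}+\kappa(s)\sum_P|1-e^{\iu\Phi_P}|^2 .
\]
Here $Z_0$ is the operator $Z$ with all phases equal to zero.
\end{lemma}

\begin{proof}
Fix a site, call it the origin, and work on its coarse triangular lattice. Let $G=(s+Z_0)^{-1}\delta_0$. This function is real and has all the symmetries of a hexagon. In any gauge, with edge phases $\omega_{xy}$, we have
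\begin{equation}\label{eq:var}
(s+Z)^{-1}(0,0)\geq2G(0)-\langle G,(s+Z)G\rangle=G(0)+\sum_{\{x,y\}}G(x)G(y)\,|1-e^{\iu\omega_{xy}}|^2 ,
\end{equation}
where the sum runs over the edges.

\smallskip
\emph{The gauge.} Shell $r$ is the set of the $6r$ sites at graph distance $r$ from the origin. In one of the six sectors we use coordinates $(i,j)$, $i,j\geq0$, with respect to two basis vectors at $60^\circ$. Write $x_i=(r-i,i)$ for the sites of shell $r$, and $y_i=(r+1-i,i)$ for those of shell $r+1$.

We draw a string from each triangle to infinity, inside its sector, so that the edge $\{x,y\}$ is crossed by exactly $n_{xy}:=|\det(x,y)|$ strings. This is done by induction on $r$. Suppose that each edge of shell $r$ is crossed by $r$ strings. The triangle $x_{i-1}x_iy_i$ adds its own string. It then sends $r+1-i$ strings through $\{x_{i-1},y_i\}$ and $i$ strings through $\{x_i,y_i\}$. The triangle $x_iy_iy_{i+1}$ thus receives $r$ strings, adds its own, and sends all $r+1$ through $\{y_i,y_{i+1}\}$. The other sectors are obtained by rotation.

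Let $\omega_{xy}$ be the signed sum of the fluxes $\Phi_P$ whose strings cross $\{x,y\}$. These phases have the prescribed fluxes, so they are an admissible gauge.

We now average \eqref{eq:var} over the choice of the origin in a period cell. Put $Q=(2L^2)^{-1}\sum_P|1-e^{\iu\Phi_P}|^2$. Pair each edge with its image under the rotation by $\pi$, so that upward and downward triangles occur equally often. By the Cauchy--Schwarz inequality, the average of $|1-e^{\iu\omega_{xy}}|^2$ is at most $n_{xy}^2Q$. On the edges of shell $1$ it equals $Q$.

Let $G_1$ be the value of $G$ on shell $1$. It is not zero: otherwise the equation $(s+Z_0)G=\delta_0$ would force $G$ to vanish beyond shell $1$, and then also at the origin. Set $\gamma=-G/G_1$. We obtain
\[
L^{-2}\tr(s+Z)^{-1}\geq G(0)+G_1^2\,(6-B)\,Q,\qquad B:=\sum_{\{x,y\}:\ \gamma(x)\gamma(y)<0}n_{xy}^2\,|\gamma(x)\gamma(y)| .
\]
We will show that $B\leq5.8$. This proves the lemma with $\kappa=G_1^2/10$.

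\smallskip
\emph{Decay of $\gamma$.} Let $H_r$ be the $\ell^2$ norm of $\gamma$ on shell $r$, and let $R_r^2=\sum_{j>r}H_j^2$. We claim that
\begin{equation}\label{eq:decay}
R_r^2\leq\tfrac18H_r^2,\quad\text{and hence}\quad R_r\leq\tfrac13R_{r-1},\qquad r\geq2 .
\end{equation}
Let $\psi$ be the restriction of $\gamma$ to the shells beyond $r$. For $x$ in shell $j\geq r$, let $\Sigma(x)$ be the sum of $\psi$ over the neighbours of $x$ in shell $j+1$. There are two such neighbours, or three if $x$ is a corner. At the corners we use
\[
(\alpha+\beta+\alpha')^2\leq(\alpha+\beta)^2+(\beta+\alpha')^2+\alpha^2+\alpha'^2 .
\]
A site beyond shell $2$ is adjacent to at most one corner of its own shell. Expanding the squares therefore gives
\[
\sum_{x\in\text{shell }r}\Sigma(x)^2\leq\sum_{j\geq r}\ \sum_{x\in\text{shell }j}\bigl(\psi(x)+\Sigma(x)\bigr)^2\leq\langle\psi,(4+Z_0)\psi\rangle .
\]
We test the equation $(s+Z_0)\gamma=0$, valid away from the origin, with $\psi$:
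\[
2R_r^2+\sum_{\text{shell }r}\Sigma^2\leq\langle\psi,(s+Z_0)\psi\rangle=-\sum_{\text{shell }r}\gamma\,\Sigma\leq\sum_{\text{shell }r}\Sigma^2+\tfrac14H_r^2 .
\]
This is \eqref{eq:decay}.

\smallskip
\emph{Shells $2$ and $3$.} Write $\gamma_{ij}$ for the value at $(i,j)$, and abbreviate $b=\gamma_{11}$, $d=\gamma_{20}$, $u=\gamma_{21}$, $v=\gamma_{30}$. Then
\[
H_3^2=12u^2+6v^2,\qquad H_4^2=6\gamma_{40}^2+12\gamma_{31}^2+6\gamma_{22}^2\leq R_3^2 .
\]
Since $\gamma=-1$ on shell $1$, the equations on shell $2$ are $sb+2d+2u=2$ and $sd+2b+2u+v=1$. They give
\begin{equation}\label{eq:bd}
b=\frac{2s-2+2v}{s^2-4}-\frac{2u}{s+2},\qquad
d=\frac{s-4-sv}{s^2-4}-\frac{2u}{s+2},\qquad
b+d=\frac{3-4u-v}{s+2}.
\end{equation}
The equations on shell $3$ are
\[
(s+1)u+v+b+d+\gamma_{31}+\gamma_{22}=0,\qquad sv+d+2u+\gamma_{40}+2\gamma_{31}=0 .
\]
By the Cauchy--Schwarz inequality they imply
\begin{equation}\label{eq:uv}
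7|u|\leq|b+d|+|v|+R_3/2,\qquad 6|v|\leq|d|+2|u|+R_3/\sqrt2 .
\end{equation}
Let $\lambda=\max\{1,\,|u|/0.076,\,|v|/0.055\}$. For $s\geq6$ we have $(2s-2)/(s^2-4)\leq5/16$ and $(s-4)/(s^2-4)\leq0.067$. Thus \eqref{eq:decay} and \eqref{eq:bd} yield
\[
R_3\leq0.105\,\lambda,\qquad|b|\leq0.335\,\lambda,\qquad|d|\leq0.097\,\lambda,\qquad|b+d|\leq0.42\,\lambda .
\]
Then \eqref{eq:uv} gives $|u|<0.076\,\lambda$ and $|v|<0.055\,\lambda$. This forces $\lambda=1$. Finally, \eqref{eq:bd} shows that
\[
(s+2)b\geq2-2|u|-\tfrac12|v|>0,\qquad(s+2)d\geq\tfrac12-2|u|-\tfrac32|v|>0 .
\]

\smallskip
\emph{The bound on $B$.} The edges within shells $1$ and $2$ do not contribute, because $\gamma$ has constant sign on each of these shells. The edges along the boundaries of the sectors have $n_{xy}=0$. The other edges contribute at most the following amounts:
\begin{align*}
\text{from shell 1 to shell 2:}\quad&12b\leq4.02,\\
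\text{from shell 2 to shell 3:}\quad&12|u|(b+4d)\leq0.66,\\
\text{within shell 3:}\quad&108|uv|\leq0.46,\\
\text{from shell 3 to shell 4:}\quad&12\bigl[(9|v|+|u|)|\gamma_{31}|+4|u||\gamma_{22}|\bigr]
\leq12R_3\sqrt{\tfrac{0.571^2}{12}+\tfrac{0.304^2}{6}}\leq0.27,\\
\text{all remaining edges:}\quad&\sum_{r\geq4}r^2\bigl(H_r^2+2H_rH_{r+1}\bigr)\leq\tfrac53R_3^2\sum_{r\geq4}r^2\,9^{4-r}\leq0.36 .
\end{align*}
In the last line we used two facts. An edge whose inner endpoint lies on shell $r$ has $n_{xy}\leq r$. Also, each site meets at most two edges with $n_{xy}\neq0$ that lead to a given adjacent shell. The five bounds add up to $5.77$.
\end{proof}

\section{Locality in the flux variables}\label{app:local}

We prove Lemma \ref{lem:local}. Fix a spanning tree of the hexagon of radius $r$. Given the fluxes $\theta$ in this hexagon, let $A^{(r)}(\theta)$ be the gauge field which has these fluxes and vanishes on the tree and on all edges outside the hexagon. Each of its $\cO(r^2)$ non-zero phases is a sum of fluxes with coefficients in $\{0,\pm1\}$.

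\begin{proof}[Proof of (i)]
By Lemma \ref{lem:gap}, the operator $X=1-h^2/49$ satisfies $\|X\|\leq\rho$ for some $\rho<1$ that does not depend on the field. Thus
\[
|h|=7\sum_{n\geq0}\binom{1/2}{n}(-X)^n .
\]
The trace of the $2\times2$ block $X^n(0,0)$ is gauge invariant, and it depends only on the fluxes within distance $r=2n+2$ of the origin. It is invariant under $\theta\mapsto-\theta$, which conjugates $h$, and under the rotation by $\pi$. Evaluating it in the gauge $A^{(r)}(\theta)$, we see that its derivatives up to order three are bounded by $\rho^{n-3}$ times a polynomial in $n$. So $\cF$ is local of order $3$ and size $1$.

For $n\leq L/8$ the diagonal blocks of $X^n$ on the torus and on the plane coincide. The rest of the series is $\cO(L^{-\infty})$ in both cases.
\end{proof}

\begin{proof}[Proof of (ii)]
Let $O$ be either $n_{0\uparrow}+n_{0\downarrow}$ or $n_{0\uparrow}n_{0\downarrow}$, and let $f(A)$ be its expectation in the ground state of $\widetilde H(A;\mu,U)$. This is a gauge invariant function.

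Every partial derivative of $\widetilde H$ with respect to edge phases, of order one, two or three, has bounded norm. Indeed, each phase enters only a bounded number of terms. The gap is uniform, so the Riesz formula for the ground state projection shows that all partial derivatives of $f$ up to order three are uniformly bounded.

Next we recall the response formula of \cite{BMNS}; see \cite{NSY} for fermions. For a smooth family of Hamiltonians with a unique ground state and a gap of at least $g'$,
\[
\partial\langle O\rangle=\iu\int_\R w(t)\,\bigl\langle\bigl[O,e^{\iu t\widetilde H}(\partial\widetilde H)e^{-\iu t\widetilde H}\bigr]\bigr\rangle\,dt .
\]
Here $w$ is bounded, depends only on $g'$, and decays faster than any power. The operator $\partial\widetilde H/\partial A_e$ is even and is supported within a bounded distance of the edge $e$. The Lieb--Robinson bound \cite{NSY} then gives
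\[
|\partial f/\partial A_e|=\cO\bigl((1+\dist(e,0))^{-\infty}\bigr).
\]

For $1\leq r\leq L/4$ put $f_r(\theta)=f(A^{(r)}(\theta))$. Let $A$ be any gauge field with flux configuration $\theta$. After a gauge transformation it agrees with $A^{(r)}(\theta)$ on the hexagon. We turn off the remaining phases one at a time. All the intermediate Hamiltonians are gapped, so
\begin{equation}\label{eq:truncate}
|f(A)-f_r(\theta)|=\cO(r^{-\infty}).
\end{equation}
Set $v_1=f_1$, $v_r=f_r-f_{r-1}$ for $2\leq r\leq L/4$, and $v_r=0$ for larger $r$. By \eqref{eq:truncate}, $\|v_r\|_\infty=\cO(r^{-\infty})$. The third partial derivatives of $v_r$ are $\cO(r^6)$. The Landau--Kolmogorov interpolation inequality, applied in two variables at a time, shows that the first and second partial derivatives are $\cO(r^{-\infty})$ as well.

Now apply \eqref{eq:truncate} with $r=\lfloor L/4\rfloor$ to all translates of $A$ and sum. This represents the total expectation in the required form, up to $\cO(L^{-\infty})$. The total expectation is invariant under $A\mapsto-A$, by complex conjugation, and under the rotation by $\pi$. We may therefore average each $v_r$ over these two symmetries. All the functions constructed here depend smoothly on $\mu$ and $U$.
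\end{proof}

\end{document}
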